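\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[english]{babel}

\newtheorem{defi}{Definition}[section]
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{recall}[defi]{Recall}
\newtheorem{theoreme}[defi]{Theorem}
\newtheorem{lemme}[defi]{Lemma}
\newtheorem{corollaire}[defi]{Corollary}
\newtheorem{remarque}[defi]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathbb P}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\pf}{\noindent\textbf{Proof:} }

\title{Curves with more than $c\,g^{7/4}$ automorphisms in characteristic $p$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a curve of genus $g\geq 2$ over an algebraically closed field of characteristic $p>0$. Henn determined the curves with at least $8g^3$ automorphisms. We prove that, for an absolute constant $c$, a curve with at least $c\,g^{7/4}$ automorphisms is a fibre product of curves $W^p-W=XR(X)+\lambda X$ with $R$ additive, a curve $y^q-y=t^m$, or a cyclic quotient of a Giulietti--Korchm\'aros or Skabelund curve. Nothing is assumed on $p$, on the $p$-rank or on fixed points, and the exponent $7/4$ is optimal. For large $g$, we deduce the list of curves with more than $12g^2$ automorphisms, and the sharp bound $3g(g+1)$ for curves that are not supersingular.
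\end{abstract}

\section{Introduction.}

\textit{Setting.} In characteristic $p>0$, wild ramification allows the automorphism group of a curve $C$ of genus $g\geq2$ to exceed the Hurwitz bound $84(g-1)$. One would like to know which curves exceed it by a wide margin. Stichtenoth shows that only the Hermitian curves reach $16g^4$ (cf. \cite{St}), and Henn lists the four families that reach $8g^3$ (cf. \cite{He}). Later work depends on whether $\Aut(C)$ fixes a point.

When it does not, much is known in the quadratic range. For $p=2$, Giulietti and Korchm\'aros study the curves of $2$-rank zero with more than $24g^2$ automorphisms (cf. \cite{GK2}). For odd $p$, after \cite{Na}, \cite{GK4} and \cite{Mo}, Tafazolian proves that $500g^2$ automorphisms force the $p$-rank to vanish (cf. \cite{T2}). He also classifies the actions without fixed point, on curves of $p$-rank zero, with $|G|>24g(g-1)$ (cf. \cite{T1}).

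When it does, the classifications known to us below Henn's bound concern $p$-groups. These are the big actions of Lehr, Matignon and Rocher (cf. \cite{LM}, \cite{MR}). Rocher parametrizes those with $|G|/g^2\geq 4/(p^2-1)^2$ (cf. \cite{Ro}). For smaller values of this ratio, her results are finiteness statements that depend on the structure of the derived subgroup.

\medskip
\emph{Motivation and purpose.} We give a single classification, valid for every $p$, which covers both situations and goes below the quadratic range. Theorem \ref{main} states that a curve with at least $c\,g^{7/4}$ automorphisms belongs to one of three families:
\begin{enumerate}
\item[I.] the fibre products of curves $W^p-W=XR(X)+\lambda X$, with $R$ additive;
\item[II.] the curves $y^q-y=t^m$;
\item[III.] the Hermitian, Suzuki and Ree curves, and some explicit cyclic covers of them.
\end{enumerate}
The exponent is optimal: the cubic equations that occur in \cite{Ro} give further curves with about $g^{7/4}$ automorphisms. We deduce that, for large $g$, Henn's list extends to three explicit families above $12g^2$ (Theorem \ref{twelve}). We also deduce that a curve of large genus with more than $3g(g+1)$ automorphisms is supersingular (Theorem \ref{ss}). Both bounds are sharp.

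The case of a fixed point is settled with the explicit bound $128(g-1)^{7/4}$ and without the classification of finite simple groups. The other case uses that classification, and we do not compute $c$. In the quadratic range and for odd $p$, that case is already contained in \cite{T1} and \cite{T2}, with explicit constants. Our proof is independent of these two papers.

\medskip
\emph{Outline of the paper.} Section 2 collects consequences of the Hurwitz formula. Section 3 treats the groups that fix a point, by bounding the affine symmetries of a non-quadratic character of $\pi_1(\A^1)$. In section 4, we show that any other large group is built on a group of Lie type of rank one. Section 5 recovers the curve from that group by means of logarithmic differentials. The classification and its consequences are in section 6.

\medskip
\textit{Notation and preliminary remarks.} The field $k$ is algebraically closed of characteristic $p$, the curve $C$ is connected, nonsingular and projective of genus $g\geq2$, and $G\subset\Aut(C)$. The letter $q$ denotes a power of $p$. The constants implied by $\ll$ and $O(\cdot)$ are absolute. We write $\Phi(P)$ for the Frattini subgroup of $P$, and $O^{p'}(G)$ for the subgroup generated by the $p$-elements of $G$.

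Let $F$ be the Frobenius and $\wp=F-\mathrm{id}$. The homomorphisms $\pi_1(\A^1)\to\F_p$ correspond to the classes of $k[X]/\wp k[X]$, that is, to the \emph{reduced} polynomials, whose exponents are all prime to $p$. A class is \emph{quadratic} if it contains some $XR(X)+\lambda X$ with $R$ additive. A product of two additive polynomials is quadratic. A curve is \emph{quadratic} if its function field is generated over $k(X)$ by roots of equations $W^p-W=f(X)$ with $f$ quadratic.

We use ramification theory as in \cite{Se} and \cite{Ka} (Chap. 1, 2). In particular, Swan conductors are integers. For a lisse sheaf $\rho$ on $\A^1$, with finite monodromy, coefficients of characteristic $\neq p$ and no invariants, one has $\dim H^1(\A^1,\rho)=\Sw(\rho)-\dim\rho$.

\section{The setting: generalities about large actions.}

\begin{defi}
Put $\Lambda(G):=|G|/(2g-2)$.
\begin{enumerate}
\item The pair $(C,G)$ is \emph{$c$-large} if $\Lambda(G)\geq c\,|G|^{3/7}$, i.e. if $|G|\geq (c\,(2g-2))^{7/4}$.
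\item It is \emph{of HKG type} (after Harbater, Katz and Gabber, see \cite{BCPS}) if a Sylow $p$-subgroup $P$ of $G$ fixes a point $\infty$, acts freely elsewhere, and satisfies $C/P\simeq\p^1$.
\end{enumerate}
\end{defi}

\begin{recall}\label{hkg}
Let $(C,G)$ be of HKG type. By the Deuring--Shafarevich formula, $C$ has $p$-rank zero, and every nontrivial $p$-subgroup of $\Aut(C)$ fixes one point and acts freely elsewhere. Hence $(C,G_1)$ is of HKG type for all $G_1\supset G$.
\end{recall}

A point $\xi$ is \emph{wild} if its stabilizer $I$ has order divisible by $p$. Then $I=P\rtimes T$, where $P$ is a $p$-group and $T$ is cyclic of order $n$ prime to $p$. For a uniformizer $\pi$ at $\xi$, put
$$d(\sigma):=v_\xi(\sigma\pi/\pi-1),\qquad D:=\sum_{\sigma\in P-\{1\}}d(\sigma).$$
The different exponent is $|I|-1+D$. Let $u$ be the largest upper break of $P$, and put $r:=n/u$. The largest upper break of $I$ is $1/r$.

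Choose a local parameter $1/t$ on $C/P$ such that $\tau^*t=\theta(\tau)\,t$ for $\tau\in T$. Let $M(j)$ be the field $\F_p[\theta^j(T)]$, viewed as a simple $\F_p[T]$-module through $\theta^j$. Then $M(i)\simeq M(j)$ if and only if $j\equiv ip^h \bmod n$ for some $h$. A \emph{simple quotient} of $P$ is a $T$-equivariant quotient that is a simple $\F_p[T]$-module.

\begin{lemme}\label{local}
\begin{enumerate}
\item One has $u/2\leq D/|P|\leq u$, and $n$ divides $D$.
\item A simple quotient $W$ of $P$ has a single break $a\leq u$, and $W^*\simeq M(a)$. So $T$ acts on $W$ through a group of order at least $r$, and $r<|W|$.
\item A representation of $I$ in characteristic $\neq p$ that is nontrivial on $P$ has dimension at least $r$.
\item If $(C,G)$ is of HKG type, then
\begin{equation}\label{genus}
2g=D-|P|+1=\sum_{i\geq2}(|P_i|-1)\geq \tfrac12\,|P|\,(u-1),\qquad\text{so}\qquad \Lambda(I)\leq \frac{4n}{u-1}.
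\end{equation}
\end{enumerate}
\end{lemme}

\pf One has $D=|P|\int_0^u(1-|P^v|^{-1})\,dv$. This gives the first inequalities and, with the Hurwitz formula, \eqref{genus}. Moreover, $D/n$ is the Swan conductor of $\mathrm{Ind}_T^I1$. The dual $W^*$ is a $T$-stable space of reduced polynomials in $t$. As it is simple, its nonzero elements have the same degree $a$, and the leading coefficient identifies it with $M(a)$. In point 3, the Swan conductor is a positive integer, and it is at most the dimension divided by $r$. $\square$

\begin{lemme}\label{sign}
Assume that $\Lambda:=\Lambda(G)>48$.
\begin{enumerate}
\item If $N$ is normal in $G$, then either $C/N\simeq\p^1$, or $C/N$ has genus at least $2$ and $\Lambda(G/N)\geq\Lambda$.
\item One has $C/G\simeq\p^1$, and one of the following holds.
\begin{enumerate}
\item[(A)] The branch locus consists of one wild point and at most one tame point. If $e\geq1$ is the tame index, then $1/\Lambda=(D-1)/|I|-1/e$.
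\item[(B)] Some wild point satisfies $\Lambda\leq 4r$.
\end{enumerate}
\item Some wild point satisfies $\Lambda\leq128\,r^2|P|\leq128\,|P|^3$.
\end{enumerate}
\end{lemme}

\pf If $C/N$ had genus $1$, then $C\to C/N$ would be branched over at least $|G/N|/24$ points, so $\Lambda\leq48$. The rest of point 1 is the Hurwitz formula.

That formula also reads $1/\Lambda=2g(C/G)-2+\sum\delta$, where $\delta=1-1/e$ at a tame branch point and $\delta=1+(D-1)/|I|$ at a wild one. As $\Lambda>42$, the quotient is rational and there is a wild branch point. Outside case (A), the remaining branch points are either one wild point or two tame points of index $2$. Then some wild point has $D\geq2$ and $1/\Lambda\geq (D-1)/|I|\geq1/(4r)$.

Point 3 is clear in case (B). In case (A), if $e\geq8r$, then $\Lambda\leq 8r$. Otherwise, write $1/\Lambda=(n\kappa-e)/(en|P|)$, where $\kappa=eD/n-|P|$ is a positive integer. If $n\geq2e$, this gives $\Lambda\leq2e|P|$. If $n<2e$, it gives $\Lambda\leq en|P|\leq2e^2|P|$. $\square$

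\medskip
The next result is a quantitative form of \cite{GK4} (Lemma 4.1).

\begin{proposition}\label{sylow}
Let $H\subset\Aut(C)$ have a normal Sylow $p$-subgroup $U$, with $\Lambda(H)>60$. Then $C/U\simeq\p^1$, and $C\to C/U$ has one or two branch points.
\begin{enumerate}
\item If there is one, then $(C,H)$ is of HKG type and $H$ fixes a point.
\item If there are two, then $H$ has a subgroup $U\rtimes T$ of index at most $2$, where $T$ is cyclic and fixes a point above each of them. Let $P,\widetilde P\subset U$ be the inertia groups there, and let $W,\widetilde W$ be simple quotients of them. Then:
\begin{enumerate}
\item $T$ acts on $W$, and on $\widetilde W$, through a group of order at least $\Lambda(H)/8$;
\item a $T$-stable subgroup $N\subset U$ having $W$ and $\widetilde W$ among its $T$-composition factors satisfies $|N|\geq(\Lambda(H)/8)^2$.
\end{enumerate}
In particular, $|H|\geq(\Lambda(H)/8)^3$.
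\end{enumerate}
\end{proposition}

\pf The group $H/U$ is tame, so $C/U$ is rational by Lemma \ref{sign} and the Hurwitz bound. Thus $H/U$ is cyclic, dihedral or of order at most $60$. If there were $\nu\geq3$ branch points, we would have $\Lambda(H)\leq|H/U|/(\nu-2)$ and $|H/U|\leq\max(60,2\nu)$, which is impossible. If $\nu=1$, the conjugates of the inertia group generate the $p$-group $U$, so the inertia group is $U$.

Let $\nu=2$. The group $T$ fixes a point in each of the two fibres, by Glauberman's lemma on coprime actions. One has
$$\frac{n}{\Lambda(U\rtimes T)}=\frac{D-1}{|P|}+\frac{\widetilde D-1}{|\widetilde P|}.$$
The right-hand side is positive, hence at least $1/4$. So $n>1$, and then $D,\widetilde D\geq2$. This gives $\Lambda(H)\leq 8n/(u+\tilde u)$, and (a) follows from Lemma \ref{local}. So does (b) when $W\not\simeq\widetilde W$.

Suppose that $W\simeq\widetilde W$ has order $p^f$. The characters $\theta$ at the two points are inverse to each other. So the breaks satisfy $ap^i+\tilde a\equiv a+\tilde ap^{f-i}\equiv0 \bmod n$ for some $0\leq i\leq f$. Hence $n\leq(u+\tilde u)\,p^{f/2}$, which gives (b). $\square$

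\begin{corollaire}\label{typeA}
If $c$ is large enough, a $c$-large pair that is not of HKG type falls under case (A).
\end{corollaire}

\pf In case (B), $|I|\geq r^2\geq\Lambda^2/16$. Largeness gives $\Lambda^4\geq c^7(2g-2)^3$. So $\Lambda(I)^3\geq c^7|I|/256$, and Proposition \ref{sylow} shows that $(C,I)$ is of HKG type. $\square$

\section{Large actions with a fixed point.}

\subsection{Preliminaries: characters invariant under translations.}

For characters of order $p$, the following lemma is close to \cite{LM} (Thm. 1.1). We need it for characters of any order.

\begin{lemme}\label{char}
Let $\chi:\pi_1(\A^1)\to\mathbb C^\times$ be a character of finite order and Swan conductor $m\geq2$, invariant under a finite group $V_0$ of translations. Assume that $\Sw(\chi^p)\neq1$. Then either $\chi$ is given by a quadratic polynomial, or $m=1+j|V_0|$ for an integer $j\geq2$.
\end{lemme}

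\pf Let $Z=\prod_{y\in V_0}(X-y)$ be the coordinate on $\A^1/V_0$. The obstruction to descending $\chi$ to the $Z$-line lies in $H^2(V_0,\mathbb C^\times)$. Through commutators, this is the group of alternating $\F_p$-valued forms on $V_0$.

Let $\ell_i$ be the additive polynomials of degree $|V_0|/p$ that induce a basis of $V_0^*$. The polynomial $\wp(\ell_j)$ is a scalar multiple of $Z$. So the translation by $y\in V_0$ lifts to the curve $W^p-W=\ell_i\,\wp(\ell_j)$ by $W\mapsto W+\ell_i(y)\,\ell_j(X)$. The commutator form of these lifts is $\pm\,\ell_i\wedge\ell_j$. Hence $\chi=\chi_1\chi_2$, where $\chi_1$ is given by an $\F_p$-linear combination of the $\ell_i\,\wp(\ell_j)$, and $\chi_2$ is the pullback of a character $\chi_0$ of the $Z$-line. The character $\chi_1$ is quadratic, with $\Sw(\chi_1)\leq1+|V_0|$.

The cover $X\mapsto Z$ has no break other than $1$. So if $\Sw(\chi_0)=1+j$ with $j\geq2$, then $\Sw(\chi_2)=1+j|V_0|$, and this is also $m$.

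Now suppose that $\Sw(\chi_0)\leq2$. If $p$ is odd, $\chi_0$ is given by a polynomial of degree at most $2$ in $Z$, so $\chi$ is quadratic. If $p=2$, it is given by a Witt vector $(\alpha Z,\beta Z)$. Then $\Sw(\chi^2)\leq1$, so $\chi^2=1$ by assumption. This means that $\alpha Z=\wp(\ell)$ with $\ell$ additive. Subtracting $\wp(\ell,0)$ leaves $(0,\beta Z+\ell^2+\ell\cdot\ell^2)$, which is quadratic. $\square$

\subsection{The classification.}

\begin{theoreme}\label{fixed}
Assume that $G=P\rtimes T$ fixes a point and that $|G|\geq128\,(g-1)^{7/4}$. Then one of the following holds.
\begin{enumerate}
\item[(a)] The curve $C$ is $y^q-y=t^m$, and $|G|\leq mq(q-1)$.
\item[(b)] The curve $C$ is quadratic. More precisely, the derived subgroup $P'$ is elementary abelian and central in $P$. The quotient $C/P'$ is a line, on which $V:=P/P'\neq0$ acts by translations and $T$ by homotheties. The dual of $P'$ is a space of quadratic polynomials whose nonzero elements have reduced degree at least $2$.
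\end{enumerate}
\end{theoreme}

\pf The pair is $8$-large. As $|G|\geq2\Lambda$, this gives $\Lambda\geq64$ and $\Lambda^3\geq2048\,|G|$. By Proposition \ref{sylow}, the pair is of HKG type. We take for $t$ a global coordinate on $C/P$. By \eqref{genus}, $u>1$ and
\begin{equation}\label{upper}
|G|\leq\Big(\frac{\Lambda}{8}\Big)^{7/3}\leq\Big(\frac{n}{2(u-1)}\Big)^{7/3}.
\end{equation}

\noindent\underline{First case: $u\geq2$.} Then $|G|\geq2r|P|$, so \eqref{upper} gives $|P|\leq r^{4/3}/2$.
\begin{enumerate}
\item \emph{We show that $P$ is a simple $T$-module.}
Every simple quotient has order greater than $r$. So $V:=P/\Phi(P)$ is simple, say of order $q=p^f>r$ and break $a$.

Suppose that $\Phi(P)\neq1$. The next factor of the lower $p$-central series is generated by commutators and $p$-th powers. So a composition factor $W$ of it occurs in $\Lambda^2V$ or in $V$. Hence $W^*$ is $M(a)$ or $M(a(1+p^i))$ with $i\leq f/2$. Therefore $|W|>r/(2\sqrt q)$, and $|P|\geq q\,|W|>r^{3/2}/2$. This is a contradiction.

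\item \emph{We show that $P^*$ consists of monomials.}
Suppose that an exponent $a_1\neq a$ occurs in $P^*$. Then $M(a_1)\simeq M(a)$. So, for some $0\leq i\leq f$, both $ap^i-a_1$ and $a-a_1p^{f-i}$ are multiples of $n$. They are nonzero, since $a$ and $a_1$ are prime to $p$. Hence $n\leq u\sqrt q$ and $|P|\geq r^2$, which is again a contradiction.

So $P^*=\F_q\,t^a$ after scaling $t$, and $n$ divides $a(q-1)$. This is (a).
\end{enumerate}

\noindent\underline{Second case: $u=1+\varepsilon$ with $0<\varepsilon<1$.} By the Hasse--Arf theorem, $P/P'$ has the single break $1$. So $K:=P'$ equals $P_2$, and $C/K$ is a line on which $G/K=V\rtimes T$ acts by affine maps. We view the characters of $K$ as characters of $\pi_1(\A^1)$. The nontrivial ones have conductor between $2$ and $1+\varepsilon|V|$.
\begin{enumerate}
\item \emph{We show that $|V|\geq n^{1/3}\varepsilon^{-4/3}$.}
First, $|V|>n$, since $T$ acts freely on $V-\{0\}$. Next, let $\rho$ be an irreducible representation of $P$ on which $K$ acts by a nontrivial character. Then $(\dim\rho)^2\leq|V|$. Its Swan conductor is an integer in the interval $(\dim\rho,\,u\dim\rho]$, so $\dim\rho\geq1/\varepsilon$. Thus $|V|\geq\varepsilon^{-2}$. The claim is a weighted geometric mean of these two bounds.

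\item \emph{We show that every character of $K$ is quadratic.}
Let $\chi$ be one that is not. Its stabilizer in $V\rtimes T$ has the form $V_0\rtimes T_0$, with $T_0$ cyclic of order $n_0$ prime to $p$. By Lemma \ref{char}, $\Sw(\chi)=1+j|V_0|$ with $j\geq2$.

As $T_0$ acts freely on $V_0-\{0\}$, one has $|V_0|\equiv1\bmod n_0$. As $\chi$ descends to the tame quotient by $T_0$, its conductor is divisible by $n_0$. So $n_0$ divides $j+1$, and
$$n_0|V_0|\leq\tfrac32\,j|V_0|\leq\tfrac32\,\varepsilon|V|.$$
The orbit of $\chi$ therefore has at least $\frac23\,n/\varepsilon$ elements. With point 1, this gives
$$|G|=|K|\,|V|\,n\geq\tfrac23\,(n/\varepsilon)^{7/3},$$
which contradicts \eqref{upper}.

\item \emph{We conclude.}
Translation changes a quadratic class by a linear one, and $K$ has no character of conductor $1$. So $V$ fixes every character of $K$, i.e. $[K,P]=[K,K]$. The left-hand side is the third term of the lower central series of $P$. The right-hand side lies in the fourth term. So both are trivial, and (b) follows. $\square$
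\end{enumerate}

\begin{remarque}
Fix $M>0$. By Theorem \ref{fixed}, a big action with $|G|/g^2\geq M$ and $g$ large has $G'\subset Z(G)$. So the other cases considered in \cite{Ro} (section 4) occur only in bounded genus.
\end{remarque}

\section{The group-theoretic structure of large actions.}

We fix a large absolute constant $q_1$. The constant $c$ is then taken large with respect to $q_1$.

\begin{recall}\label{rk1}
Say that $L$ is \emph{of rank one} if it is quasi-simple and $L/Z(L)$ is $PSL_2(q)$, $PSU_3(q)$, $Sz(q)$ or $Ree(q)$, with $q\geq q_1$. We use the following facts (cf. \cite{GLS}).
\begin{enumerate}
\item The Schur multiplier of $L/Z(L)$ has order prime to $p$. A Sylow $p$-subgroup $U$ has order $q$, $q^3$, $q^2$, $q^3$ respectively, and meets its other conjugates trivially.
\item The normalizer $U\rtimes T_L$ has index $b=|U|+1$. One has $b\ll|L|^{3/7}$, and $b\ll|L|^{2/5}$ except for the Ree groups.
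\item The group $V=U/\Phi(U)$ has order $\tilde q=q,\,q^2,\,q,\,q$ respectively. The torus $T_L$ is cyclic of order dividing $\tilde q-1$, and acts on $V\simeq\F_{\tilde q}$ through a subgroup of index at most $3$ in $\F_{\tilde q}^\times$. In particular $|T_L|\gg b^{1/3}$.
\item The group $U$ has a $T_L$-stable central series whose factors are simple $T_L$-modules of order at least $q$. The first factor is $V$, and no other is isomorphic to $V$.
\end{enumerate}
\end{recall}

\begin{theoreme}\label{struct}
There is an absolute constant $c$ such that every $c$-large pair $(C,G)$ is of HKG type, and either $G$ fixes a point or $O^{p'}(G)$ is of rank one.
\end{theoreme}

In the second case, $G=O^{p'}(G)\,I$ with $I$ solvable. So $G$ has at most one non-abelian composition factor. In the rest of this section, $(C,G)$ is $c$-large and $\Lambda=\Lambda(G)$. By Lemma \ref{sign}, the Sylow $p$-subgroups of $G$ are large when $c$ is.

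\subsection{Two sufficient conditions.}

\begin{lemme}\label{bdd}
Suppose that a subgroup $H$ of index $O(1)$ in $G$ has a normal Sylow $p$-subgroup. Then $(C,G)$ is of HKG type and $G$ fixes a point.
\end{lemme}

\pf By Proposition \ref{sylow}, $(C,H)$ is of HKG type and $H$ fixes a point $\infty$. The $G$-orbit of $\infty$ has $O(1)$ points. By Recall \ref{hkg}, its size is $1$ modulo the order of a Sylow $p$-subgroup of $G$. So its size is $1$. $\square$

\begin{lemme}\label{comp}
Let $L$ be a normal subgroup of $G$ of rank one. Suppose that $p\nmid[G:L]$ or that $C_G(L)=1$. Then $(C,G)$ is of HKG type and $L=O^{p'}(G)$.
\end{lemme}

\pf Suppose that the pair is not of HKG type. Then we are in case (A), by Corollary \ref{typeA}. Choose $G_1\supset L$ such that $G_1/L$ is a Hall $p'$-subgroup of $G/L$. This is possible because $\mathrm{Out}(L)$ is solvable, and $[G:G_1]\ll\log q$.

For a Ree group, one even has $[G:G_1]\leq3$. Otherwise $G$ would have a quotient $\Z/9\Z$, so $I$ would have an upper break at least $3$. But the formula in (A) gives $1/r\leq2D/|I|<3$.

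So in all cases $H:=N_{G_1}(U)$ satisfies $\Lambda(H)\gg c$. By Proposition \ref{sylow}, the cover $C\to C/U$ has two branch points. The points above them are conjugate under $G$. An element $\gamma$ carrying one to the other normalizes $U$, because distinct conjugates of $U$ meet trivially. Thus $\gamma$ exchanges the two branch points on $C/U\simeq\p^1$, and it inverts $T\cap L$ modulo $U$.

Now $T\cap L$ acts on $V$ through a subgroup $\langle\zeta\rangle$ of index at most $6$ in $\F_{\tilde q}^\times$. We have just seen that $\zeta$ and $\zeta^{-1}$ are conjugate over $\F_p$. So $\zeta$ has order at most $\sqrt{\tilde q}+1$, a contradiction.

Hence the pair is of HKG type. A Sylow $p$-subgroup $P\supset U$ of $G$ permutes freely the fixed points of the $|U|$ other conjugates of $U$. So $P=U$. $\square$

\subsection{Case: $G$ is almost simple.}

\begin{proposition}\label{simple}
If $G$ is almost simple, then its socle $S$ is of rank one.
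\end{proposition}

\pf The order of $S$ is large, so $S$ is alternating or of Lie type. We use the wild point given by Lemma \ref{sign}.3.
\begin{enumerate}
\item \emph{We exclude alternating groups and groups of Lie type in characteristic $\neq p$.}
In these cases, $G$ has a faithful representation of dimension $O((\log|G|)^2)$ in characteristic $\neq p$. One takes the permutation module, or induces the adjoint module from $S$. By Lemma \ref{local}, $r\ll(\log|G|)^2$.

Moreover, $|P|\leq|G|^{1/3+o(1)}$. For $A_m$, this follows from $|P|\leq2^m$. For a group of Lie type of absolute rank $l$ and parameter $q_*$, the group $P\cap S$ normalizes a maximal torus (cf. \cite{SS}, II.5). So $|P\cap S|\leq4^l(q_*+1)^l$, while the algebraic group has dimension at least $l(l+2)$.

Thus $\Lambda\leq|G|^{1/3+o(1)}$, a contradiction.

\item \emph{We choose a parabolic subgroup of small index.}
It remains to exclude the groups in characteristic $p$ whose building has rank at least $2$. After passing to a subgroup of index at most $6$, we may assume that $G$ preserves the types of parabolic subgroups. One has $|P|\gg c^{1/3}|G|^{1/7}$. So $P\cap S\neq1$, and $|P|$ exceeds the order $q_\alpha$ of every root subgroup, since $q_\alpha\ll|S|^{2/15}$.

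By the Borel--Tits theorem (cf. \cite{GLS}, section 3.1), $I$ normalizes a maximal parabolic subgroup $Q$ of $S$. Let $\alpha$ be its node and $\alpha^*$ the opposite node. Let $\mathcal X$ be the set of parabolic subgroups obtained by deleting the nodes $\alpha$ and $\alpha^*$.

We claim that $|\mathcal X|\ll|S|^{3/7}$. For a classical group, the Levi subgroup has at least a quarter of the dimension of the algebraic group, so $|\mathcal X|\leq|S|^{3/8+o(1)}$. For an exceptional group, one needs a seventh, and the smallest Levi dimensions are as follows.
$$\begin{array}{|c|c|c|c|c|c|c|c|}\hline
S&G_2&{}^3D_4&F_4&{}^2F_4&E_6,\ {}^2E_6&E_7&E_8\\ \hline
\text{Levi subgroup}&4&6&12&8&16&27&36\\ \hline
\text{whole group}&14&28&52&52&78&133&248\\ \hline
\end{array}$$
So the stabilizer $H\subset G$ of a point of $\mathcal X$ satisfies $\Lambda(H)\gg c$.

\item \emph{We exhibit three $I$-stable subsets of $\mathcal X$.}
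Let $O_0$, $O_1$, $O_2$ be the $Q$-orbits given by the elements $1$, $s_\alpha$, $w_0$ of the Weyl group. They are $I$-stable.

To see that they are distinct, let $\omega$ be the fundamental weight of $\alpha$, and put $\omega_1=\omega-w_0\omega$. The function $w\mapsto\langle\omega,w\omega_1\rangle$ is constant on the relevant double cosets. It takes different values at $1$ and at $s_\alpha$. Its values at these two elements exceed its value at $w_0$ by $\langle2\omega,\omega_1\rangle$ and $\langle\omega+s_\alpha\omega,\omega_1\rangle$. Both numbers are positive, since $\omega+s_\alpha\omega$ is dominant and nonzero in rank at least $2$.

By the Bruhat decomposition, $|O_0|$ is prime to $p$, and the $p$-part of $|O_1|$ is $q_\alpha$.

\item \emph{We contradict the Hurwitz formula for $H$.}
Each non-regular $I$-orbit in $\mathcal X$ gives a branch point of $C\to C/H$, whose inertia group is the corresponding stabilizer. As $|P|>q_\alpha$, the set $O_1$ gives a wild branch point, with $\delta\geq1$. The group $P$ also fixes some $x\in O_0$.

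If the stabilizer of $x$ in $I$ is $P$, this point contributes $\delta\geq2-2/|P|\geq3/2$. Otherwise it contributes $\delta\geq1$, and some nontrivial $p'$-element of $I$ fixes $x$. The unipotent radical of $x$ is transitive on the parabolic subgroups opposite to $x$. By Glauberman's lemma, the $p'$-element fixes one of them, which lies in $O_2$. This gives a third branch point, with $\delta\geq1/2$.

In both cases $1/\Lambda(H)\geq1/2$, a contradiction. $\square$
\end{enumerate}

\subsection{Proof of Theorem \ref{struct}.}

We argue by induction on $|G|$. Suppose first that $G$ has an abelian minimal normal subgroup $N$. Put $\bar C=C/N$ and $\bar G=G/N$. We apply Lemma \ref{sign}.1, together with either the induction hypothesis or Dickson's list of the finite subgroups of $PGL_2(k)$. This leaves three possibilities:
\begin{itemize}
\item $\bar G$ has a $p'$-subgroup of index $O(1)$, in which case Lemma \ref{bdd} applies;
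\item[($\alpha$)] $\bar G=\bar P\rtimes\bar T$ fixes a point $\infty$, the group $\bar P$ acts freely elsewhere, and $\bar C/\bar P\simeq\p^1$;
\item[($\beta$)] $\bar L=O^{p'}(\bar G)$ is of rank one, and $\bar C$ has $p$-rank zero.
\end{itemize}

\begin{enumerate}
\item \emph{Case: $N\simeq(\Z/\ell\Z)^d$ with $\ell\neq p$, and ($\alpha$) holds.}
If $\bar P$ centralizes $N$, we apply Lemma \ref{bdd}. Otherwise $N^{\bar P}=0$, and we look for a contradiction.

Let $I$ be the stabilizer of a point above $\infty$. The group $I\cap N$ commutes with $P$, so it is trivial, and $I\simeq\bar G$. By Lemma \ref{local}, $r\leq d$.

If $C\to\bar C$ is ramified, it is branched over an orbit of at least $|\bar G|/n$ points. Since $|P|$ is large,
$$\frac1\Lambda\geq\frac{D-|P|-1}{|I|}+\frac1{2n}\geq\frac{D}{4|I|}\geq\frac1{8r}.$$
If $C\to\bar C$ is \'etale, then $N^*$ embeds in $H^1(\bar C,\F_\ell)$. So the sheaf $N$ on $\bar C/\bar P-\{\infty\}$ has nonzero $H^1$, which gives $d(u-1)\geq1$. By \eqref{genus}, $\Lambda\leq4ru/(u-1)\leq4d(d+1)$.

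In both cases $\Lambda\ll(\log|G|)^2$, a contradiction.

\item \emph{Case: $N\simeq(\Z/\ell\Z)^d$ with $\ell\neq p$, and ($\beta$) holds.}
If $\bar L$ acts nontrivially on $N$, then $d\geq(q-1)/2$ by \cite{LS}. So $\Lambda\leq128\,q^9\ll(\log|G|)^9$, a contradiction. Otherwise, the derived subgroup of the preimage of $\bar L$ is of rank one, and its index in $G$ is prime to $p$. Lemma \ref{comp} applies.

\item \emph{Case: $N$ is a $p$-group.}
Under ($\alpha$), Lemma \ref{bdd} applies. We show that ($\beta$) is impossible.

Under ($\beta$), the pair is not of HKG type. Otherwise $G$ would fix the fixed point of $N$, and would be solvable. So all wild points are conjugate. Let $U$ be a Sylow $p$-subgroup of $G$, and put $H=N_G(U)$. Then $\Lambda=b\,\Lambda(H)$, where $b=|U/N|+1$. So $\Lambda(H)\gg c$, and Proposition \ref{sylow}.2 applies. Note that $|G|\gg b^2|N|\,|T|$.

Suppose that $\bar L$ acts nontrivially on $N$. Then $|N|\geq(b-1)^2$. This is clear if $b-1=p$. Otherwise, write $b-1=p^f$ and use a Zsigmondy prime divisor of $p^{2f}-1$, which divides $b$ and hence $|GL(N)|$. A simple quotient of $U/N$ is a quotient of $P$ or of $\widetilde P$, because $\p^1$ is simply connected. So $\Lambda(H)\leq8b$ by (a). Also $|T|\geq\Lambda(H)/8$. Hence $|G|\gg b^4\Lambda(H)\gg\Lambda^{7/3}$.

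Suppose that $\bar L$ centralizes $N$. Its preimage is then $N\times L$ with $L\simeq\bar L$. As $\bar C$ has $p$-rank zero, $N$ has a nontrivial stabilizer at some wild point, hence at all of them. So $P\cap N$ and $\widetilde P\cap N$ contain simple $T$-modules $W$ and $\widetilde W$. These are quotients of $P$ and $\widetilde P$, by projection to $N$ and Maschke's theorem. By (b), $|N|\gg\Lambda(H)^2$. As $T\cap L$ acts trivially on $W$, (a) gives $|T|\gg b^{1/3}\Lambda(H)$. Again $|G|\gg\Lambda^{7/3}$.

In both cases, this contradicts $|G|\leq(\Lambda/c)^{7/3}$.
\end{enumerate}

Suppose now that the socle of $G$ is a product $S_1\times\dots\times S_h$ of non-abelian simple groups. If $h=1$, we conclude by Proposition \ref{simple} and Lemma \ref{comp}. We assume $h\geq2$ and look for a contradiction.

\begin{enumerate}\setcounter{enumi}{3}
\item \emph{We show that $h=2$.}
Let $1\leq i\leq2$ with $i<h$. The subgroup normalizing each of $S_1,\dots,S_i$ has index $j\leq h!/(h-i)!$ in $G$. Let $A$ be its image in $\Aut(S_1\times\dots\times S_i)$. Then $|G|\geq60^{h-i}j|A|$ and $60^{3(h-i)}\geq j^4$, so $\Lambda/j\geq c\,|A|^{3/7}$. Hence $A$ acts on a quotient of $C$ that is either rational or $c$-large.

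For $i=2$, the group $A$ has two non-abelian composition factors. This contradicts Dickson's list or the induction hypothesis, so $h=2$. For $i=1$, we find that $S_1$ has order $O(1)$, or else is of rank one with $p\nmid[A:S_1]$. The same holds for $S_2$.

\item \emph{We exclude $h=2$.}
Let $U_i$ be a Sylow $p$-subgroup of $S_i$. As $G$ is large, we may assume that $S_2$ is of rank one.

If $|S_1|=O(1)$, apply Proposition \ref{sylow} to the normalizer of $U_2$ in $C_G(S_1)$, whose index in $G$ is $\ll|G|^{3/7}$. Then $S_1$ acts faithfully on $C/U_2\simeq\p^1$ and preserves a set of one or two points. This is absurd.

Otherwise, apply it to the normalizer of $U=U_1\times U_2$ in $N_G(S_1)$, whose index is again $\ll|G|^{3/7}$. This normalizer acts on $C/U\simeq\p^1$ and preserves a set of one or two points. So the group $T_0$ of squares in $T_{S_1}\times T_{S_2}$ fixes exactly two points of $C/U$. Since $C_U(T_0)=1$, Glauberman's lemma shows that $T_0$ fixes exactly two points of $C$.

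An element that normalizes $T_0$ and fixes one of these points centralizes $T_0$, as one sees on the tangent line. So $[N_G(T_0):C_G(T_0)]\leq2$. But the Weyl groups of $S_1$ and $S_2$ induce a group of order $4$ on $T_0$. $\square$
\end{enumerate}

\section{Large actions without a fixed point.}

We consider the following curves, where $q=2q_0^2$ in the second row and $q=3q_0^2$ in the third.

\medskip
\noindent\begin{tabular}{|c|c|c|c|}\hline
curve & equations & $\tilde q$ & $e_0$\\ \hline\hline
Hermitian & $y^q+y=x^{q+1}$ & $q^2$ & $q^2-q+1$\\ \hline
Suzuki, $p=2$ & $y^q-y=x^{q_0}(x^q-x)$ & $q$ & $q-2q_0+1$\\ \hline
Ree, $p=3$ & $y^q-y=x^{q_0}(x^q-x),\quad z^q-z=x^{2q_0}(x^q-x)$ & $q$ & $q-3q_0+1$\\ \hline
\end{tabular}

\begin{recall}[\cite{GK3}]\label{gk}
Let $C$ have genus $g\geq2$. Suppose that $\Aut(C)$ fixes no point, and that some point is fixed by a $p$-group of order greater than $pg/(p-1)$. Then $C$ is a curve $y^2=x^q-x$ or one of the three curves above.
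\end{recall}

\begin{theoreme}\label{nofix}
Let $(C,L)$ be of HKG type, with $L$ of rank one. If $L/Z(L)=PSL_2(q)$, then $C$ is $t^m=x^q-x$ with $m\mid q+1$. Otherwise, $C$ is the cover $t^m=x^{\tilde q}-x$ of the corresponding curve of the table, with $m\mid e_0$.
\end{theoreme}

\pf Let $I=P\rtimes T$ be the stabilizer of $\infty$. The orbit $\Omega$ of $\infty$ has $b=|P|+1$ points, and it is the only wild orbit. The group $T$ fixes a second point $0\in\Omega$. Choose the coordinate $t$ on $C/P$ so that $\mathrm{div}(t)=\Omega-b\,\infty$. Let $m$ be the smallest break of $P$. As $V$ is simple, $V^*\simeq M(m)$, and $d(\sigma)=m$ for all $\sigma\notin\Phi(P)$.

\begin{enumerate}
\item \emph{We determine the branch locus of $L$.}
By \eqref{genus}, $2g-2=D-b$. The Hurwitz formula for $L$ then shows that the tame branch points satisfy $\sum(1-1/e_i)=1-D/(bn)<1$. So there is at most one, and its index $e\geq1$ satisfies
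\begin{equation}\label{eD}
eD=bn.
\end{equation}

\item \emph{We show that $D\leq\frac54\,m|P|$ and $u<2m$.}
For $PSL_2(q)$ this is clear, since $u=m$. In the other cases, there is a character $\rho$ of $L$, without trivial constituent, that takes a constant value $\kappa$ on $\Phi(P)-\{1\}$. It is read from \cite{SF}, \cite{Su} and \cite{Wa}:
$$\begin{array}{|c|c|c|}\hline
L/Z(L)&\text{degrees of the constituents of }\rho&\kappa\\ \hline
PSU_3(q)&q(q^2-q+1)&q\\ \hline
Sz(q)&(q-1)(q-2q_0+1)&2q_0-1\\ \hline
Ree(q)&q(q^2-q+1)\ \text{ and }\ (q^2-1)(q-3q_0+1)&3q_0-1\\ \hline
\end{array}$$
In each case $\rho(1)\leq2|P|$.

After a Kummer base change of degree $e$, the cover $C\to C/L$ becomes an \'etale cover of $\A^1$. It remains connected, since $L$ is perfect. Hence $e\,\Sw(\rho)\geq\rho(1)$, where
$$\Sw(\rho)=\frac1{|I|}\sum_{\sigma\in P-\{1\}}d(\sigma)\,(\rho(1)-\rho(\sigma)).$$
By \eqref{eD}, this reads $\sum d(\sigma)\rho(\sigma)\leq\rho(1)D/b$. On the other hand,
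$$\sum d(\sigma)\rho(\sigma)=m\sum\rho(\sigma)+\kappa\,\big(D-m(|P|-1)\big)\geq-m\rho(1)+\kappa\,(D-m|P|).$$
So $(\kappa-2)D\leq(\kappa+2)\,m|P|$, which gives the first claim because $q\geq q_1$. The nontrivial ramification groups have order at least $q$. So $D\geq u|P|(1-1/q)$, and the second claim follows.

\item \emph{We describe the logarithmic forms with poles in $\Omega$.}
The form $\omega_\infty=dt/t$ is $I$-invariant. Its divisor is $D\,\infty-\Omega$, and it has residue $1$ at each pole. Let $\omega_a$, for $a\in\Omega$, be its translates under $L$, and put $Y_a=\omega_a/\omega_\infty$.

Let $\mathcal C$ be the Cartier operator. A form fixed by $\mathcal C$ has simple poles with residues in $\F_p$. As $C$ has $p$-rank zero, it is determined by these residues. So the forms fixed by $\mathcal C$ and regular outside $\Omega$ are spanned by the $\omega_a$.

\item \emph{We show that an exponent $0<j<2m$ occurring in the expansion of some $Y_a$ at the point $0$ satisfies $j\geq m$ and $M(j)\simeq M(m)$.}
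One has $Y_\infty=1$, and $Y_0$ vanishes to order $D\geq2m$. For the other points $a$, one has $\omega_a=\sigma^*\omega_\infty$ for some $\sigma$ in the wild inertia group $P^0$ at $0$. The function $t$ is a uniformizer at $0$. Write $\sigma^*t=t\,(1+\sum_{j\geq m}c_j(\sigma)t^j)$. Then
$$Y_a\equiv1+\sum_{m\leq j<2m}j\,c_j(\sigma)\,t^j \mod t^{2m}.$$
For $j<2m$, the map $c_j:P^0\to k$ is a homomorphism, and it is $T$-equivariant of weight $j$. It factors through the simple module $P^0/\Phi(P^0)$. Since $c_m\neq0$, the claim follows.

\item \emph{We show that $C\to C/P$ is the pullback of a $P$-cover of the line with coordinate $w=t^m$.}
The cover is given by a homomorphism $\varphi:\pi_1(\A^1,0)\to P$. Let $(K_i)$ be the central series of Recall \ref{rk1}, with $K_0=P$. Assume that $\varphi$ modulo $K_i$ comes from the $w$-line, and put $W=K_i/K_{i+1}$.

The affine line has $p$-cohomological dimension $1$. So the homomorphism defined on the $w$-line lifts to a homomorphism $\varphi'$ with values in $P/K_{i+1}$. It differs from $\varphi$ by a homomorphism to $W$. This difference is given by reduced polynomials $h_\chi(t)$, depending linearly on $\chi\in W^*$. After modifying $\varphi'$, we may assume that no exponent of any $h_\chi$ is divisible by $m$. We have to show that every $h_\chi$ vanishes.

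Let $\zeta$ be a primitive $m$-th root of unity. The polynomial $h_\chi(\zeta t)-h_\chi(t)$ has the same exponents as $h_\chi$. It describes the difference between $\varphi$ and its pullback under $t\mapsto\zeta t$. This difference is $T$-equivariant, and its breaks are at most $u$. So every exponent $j$ of $h_\chi$ satisfies $j<2m$ and $M(j)\simeq W^*$. If $i=0$, the breaks are at most $m$, so $j<m$.

Let $C_i'$ be the cover of the $w$-line with group $P/K_i$. There is a function $z$ on $C$ with $z^p-z=f_0+h_\chi$, where $f_0$ is regular on $C_i'-\{\infty\}$. As $h_\chi$ is reduced,
$$\mathcal C(z\,\omega_\infty)=z\,\omega_\infty-\mathcal C(f_0\,\omega_\infty).$$
The forms $f\,dw/w$, with $f$ regular on $C_i'-\{\infty\}$, make up a union of finite-dimensional $\mathcal C$-stable spaces. Since $k$ is algebraically closed, $\mathcal C-1$ is surjective on each of them. So there is such a function $f$ for which $(z+f)\,\omega_\infty$ is fixed by $\mathcal C$. By point 3, $z+f$ is a linear combination of the $Y_a$.

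At the point $0$, the functions $f_0$ and $f$ are power series in $t^m$. So $z+f$ is a power series in $t^m$ minus $h_\chi+h_\chi^p+\cdots$. If $h_\chi\neq0$, its least exponent $j$ therefore occurs in $z+f$. By point 4, $j\geq m$ and $M(j)\simeq V^*$. For $i=0$, this contradicts $j<m$. For $i>0$, it contradicts $W\not\simeq V$.

\item \emph{We identify the curve.}
By point 5, $\mu_m$ acts on $C$, commutes with $P$ and fixes $\Omega$ pointwise. The pointwise stabilizer of $\Omega$ in $\Aut(C)$ is cyclic, by Recall \ref{hkg}, and $L$ normalizes it. So $L$ acts on $C'=C/\mu_m$, with central kernel. The breaks of $P$ on $C'$ are its breaks on $C$ divided by $m$. In particular, the first one is $1$, and $D'=D/m$.

For $PSL_2(q)$, the curve $C'$ is rational, and $w=x^q-x$ in suitable coordinates. Here $D'=q-1$, and we put $e_0=q+1$.

In the other cases, $C'$ has genus $g'\geq2$, and $2g'\leq|P|/4+1$ by point 2. So Recall \ref{gk} applies to $C'$, say with parameter $q^*$. The type of $C'$ is that of $L$. Indeed, the least degrees of the projective representations of the four families in characteristic $p$ are $2,3,4,7$. Moreover, Suzuki groups have order prime to $3$, and Ree groups have abelian Sylow $2$-subgroups, unlike $PSU_3(q)$.

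Let $P^*\supset P$ be a Sylow $p$-subgroup of $\Aut(C')$. Formula \eqref{genus} holds for both groups, so $\Phi(P^*)=P^*_2=P_2=\Phi(P)$. Hence $q^*=q$ and $P^*=P$. Therefore $w=x^{\tilde q}-x$ up to a scalar.

Finally, $e_0D'=b(\tilde q-1)$ in all four cases, by \eqref{genus} and the known genera. With \eqref{eD}, this gives $e_0=m\,e\,(\tilde q-1)/n$. As $n$ divides $\tilde q-1$, we get $m\mid e_0$. $\square$
\end{enumerate}

\section{Classification of the curves with many automorphisms.}

\subsection{Above $c\,g^{7/4}$.}

\begin{theoreme}\label{main}
There is an absolute constant $c$ with the following property. Let $C$ be a curve of genus $g\geq2$, in any characteristic $p>0$, with $|\Aut(C)|\geq c\,g^{7/4}$. Then $C$ is one of the following:
\begin{enumerate}
\item[I.] a quadratic curve;
\item[II.] a curve $y^q-y=t^m$, with $m\geq2$ prime to $p$;
\item[III.] the cover $t^m=x^{\tilde q}-x$ of a Hermitian, Suzuki or Ree curve, with $m\mid e_0$.
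\end{enumerate}
If $\Aut(C)$ fixes a point, then $C$ is of type I or II. Otherwise, $C$ is of type III, or of type II with $m\mid q+1$.
\end{theoreme}

\pf Apply Theorem \ref{fixed} in the first case, and Theorems \ref{struct} and \ref{nofix} in the second. $\square$

\begin{remarque}\label{opt}
The exponent $7/4$ is optimal. Let $p\geq5$, and consider the curve
$$y^q+y=x^{q+1},\qquad z^{q^2}-z=x^{2q}(x^{q^2}-x),$$
which comes from Auer's ray class fields (cf. \cite{Au} and \cite{Ro}, section 5.3.2). Its space of Artin--Schreier classes is
$$\{\alpha X^{1+q}:\ \alpha^q=-\alpha\}\ \oplus\ \{\beta^qX^{2+q}-\beta X^{1+2q}:\ \beta\in\F_{q^2}\}.$$
This space is stable under the affine group of $\F_{q^2}$. So the curve has genus $q^4-(q^2+q)/2$, and it has at least $q^5(q^2-1)\sim g^{7/4}$ automorphisms.

It is not in the list. Indeed, let $B$ be a $p$-group acting with rational quotient and with a single ramified point, all of whose breaks are at least $2$. By \eqref{genus}, $B$ is the second ramification group of a Sylow $p$-subgroup of $\Aut(C)$. So the cover $C\to C/B$ is intrinsic. Here it is abelian, has two breaks and is not quadratic. It is quadratic for type I, which includes the Hermitian curve. It has one break for type II, and it is non-abelian for type III with $m\geq2$.
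\end{remarque}

\subsection{Above $12\,g^2$.}

\begin{theoreme}\label{twelve}
There is an absolute constant $g_0$ such that every curve of genus $g\geq g_0$ with more than $12g^2$ automorphisms is one of the following:
\begin{enumerate}
\item a quotient of a curve $y^q-y=\sum_j a_j\,x^{1+q^{2j+1}}$ by a group of translations of $y$;
\item a curve $y^q-y=t^m$ with $m\mid q+1$;
\item a curve of type III.
\end{enumerate}
\end{theoreme}

\pf By Theorem \ref{main}, we may assume that $G=\Aut(C)$ fixes a point. In case (a) of Theorem \ref{fixed}, $2g=(m-1)(q-1)$, so $|G|\leq12g^2$. We are therefore in case (b).

Let $A$ be the dual of $P'$, viewed as a space of reduced polynomials. Then $|G|=|A|\,|V|\,n$. For $f=XR(X)+\lambda X\neq0$ in $A$, write $R=\sum_{i\leq s(f)}a_iF^i$ with $a_{s(f)}\neq0$, and put $R^*=\sum F^{-i}a_i$. One has $f(X+y)-f(X)\equiv(R+R^*)(y)\,X$. So $V$ lies in the kernel of $R+R^*$, which has order $p^{2s(f)}$. Moreover, $2g=\sum_{f\neq0}p^{s(f)}$. Let $n_0$ be the order of the kernel of $T$ acting on $A$. Then $n\leq n_0(|A|-1)$.
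\begin{enumerate}
\item \emph{We show that $n_0\geq3$.}
One has $2g\geq(|A|-1)|V|^{1/2}$, so $|G|/g^2\leq4n_0|A|/(|A|-1)$. This is at most $12$ when $n_0\leq2$, since $n_0$ is prime to $p$.

\item \emph{We show that $|V|=p^{2s}$, where $s=\max s(f)$.}
All exponents occurring in $A$ are multiples of $n_0$. Let $h$ be least with $p^h\equiv-1\bmod n_0$. The exponents are then of the form $1+p^i$, with $i$ an odd multiple of $h$. Moreover, $V$ is a vector space over $\F_p(\mu_{n_0})=\F_{p^{2h}}$.

So if $|V|<p^{2s}$, then $|V|\leq p^{2s-2h}$. As $2g\geq|A|\,p^s/2$, this would give $|G|/g^2\leq16\,(p^h+1)/p^{2h}\leq12$.

\item \emph{We conclude.}
All the operators $R+R^*$ now have kernel $V$, so they are proportional. Thus $A=A_0f_0$ for some $f_0=XR_0(X)$ and some subgroup $A_0\subset k$. Each $\lambda\in A_0$ satisfies $R_0^*\lambda=\lambda R_0^*$. So $A_0\subset\F_q$, where $q=p^{i_0}$ and $i_0$ is the greatest common divisor of the indices $i$ occurring in $R_0$. These indices are odd multiples of $i_0$. This is the first family. $\square$
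\end{enumerate}

The constant $12$ cannot be lowered. For $p=3$, the curve $y^3-y=x^{1+9^s}+x^2$ has genus $9^s$ and a group of order $3\cdot3^{4s}\cdot4=12g^2$. It is not in the list, by the argument of Remark \ref{opt}.

\subsection{Curves that are not supersingular.}

\begin{theoreme}\label{ss}
There is an absolute constant $g_0$ such that every curve of genus $g\geq g_0$ that is not supersingular satisfies
$$|\Aut(C)|\leq3g(g+1).$$
Equality holds if and only if $p\equiv1\bmod3$ and $C$ is a curve $y^q-y=t^3$.
\end{theoreme}

\pf Assume that $|\Aut(C)|\geq3g(g+1)$, so that Theorem \ref{main} applies. Quadratic curves are supersingular, since their Jacobians are isogenous to products of Jacobians of the curves $W^p-W=XR(X)$ of \cite{GV}. The curves of type III are quotients of the maximal curves of \cite{GK1} and \cite{Sk}, which correspond to $m=e_0$. The curves of type II with $m\mid q+1$ are quotients of the Hermitian curve. All of these are supersingular.

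There remains case (a) of Theorem \ref{fixed}, with $m\geq3$. Then $q\leq g+1$, and
$$|\Aut(C)|\leq mq(q-1)=\frac{2m}{m-1}\,gq\leq3g(g+1),$$
with equality only for $m=3$. The curve $y^q-y=t^3$ has genus $q-1$ and at least $3q(q-1)$ automorphisms. Its Frobenius eigenvalues are cubic Gauss sums. By Stickelberger's theorem, their slopes are $1/2$ if $p\equiv2\bmod3$, and $1/3$ and $2/3$ if $p\equiv1\bmod3$. $\square$

\end{document}
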